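# Standard bases for the unipotent Specht modules of $GL_n(q)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dipper and James conjectured a $q$-analogue of the standard basis theorem for the unipotent Specht modules of $GL_n(q)$. It was proved for two-part partitions, in a stronger form involving Schubert cells. We construct an explicit basis for every partition, with $q^{\operatorname{maj}t}$ elements for each standard tableau $t$. We also show that the stronger form is false for every $q$.

## 1. The problem and the results

Let $\mathbb F=\mathbb F_q$ and let $\theta$ be a nontrivial additive character of $\mathbb F$. Let $R_0\subset\mathbb C$ be the ring generated by $q^{-1}$ and the values of $\theta$, and let $R$ be a commutative $R_0$-algebra. *Points* and *lines* are subspaces of dimension 1 and 2.

A *flag* in $V=\mathbb F^n$ is a chain $F=(V=F^1\supseteq\dots\supseteq F^{N+1}=0)$. Its *weight* $\alpha$ is given by $\alpha_i=\dim F^i/F^{i+1}$. The permutation module $M^\alpha$ consists of the $R$-valued functions on flags of weight $\alpha$, and $[F]$ is the indicator function of $F$.

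For a partition $\lambda$ of $n$, the *Specht module* $S^\lambda$, in James's kernel intersection description [J], consists of the $f\in M^\lambda$ satisfying
$$\sum_{D\subseteq X\subseteq F^i,\ \dim X=\dim F^{i+1}} f(F^1,\dots,F^i,X,F^{i+2},\dots)=0 \tag{1}$$
for all $F$, all $i$, and all $F^{i+2}\subseteq D\subseteq F^i$ with $\dim D<\dim F^{i+1}$.

Let $V_a=\langle e_1,\dots,e_a\rangle$ and let $U$ be the upper unitriangular group. Identify a word $w$ of content $\lambda$ with the row-standard tableau having $a$ in row $w_a$. Put $F_w^i=\langle e_a:w_a\ge i\rangle$. The *Schubert cell* $C_w=UF_w$ consists of the flags with
$$\dim (F^i\cap V_a)=d_w(i,a):=\#\{b\le a:w_b\ge i\}\quad\text{for all }i,a.$$
The Bruhat order is given by $w\le w'$ if and only if $d_w\ge d_{w'}$. Put $\operatorname{Des}w=\{a:w_a<w_{a+1}\}$ and $\operatorname{maj}w=\sum_{a\in\operatorname{Des}w}a$.

### The conjecture

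The standard basis conjecture of Dipper and James (see [DJ, BDJL, G]) has a basic form and a stronger form.

**(A)** For each standard $\lambda$-tableau $t$ there are a polynomial $f_t\in\mathbb Z[x]$ with $f_t(1)=1$ and a set $\mathcal B_t$ of $f_t(q)$ elements, defined uniformly in $q$ and independently of the coefficient field, such that $\bigsqcup_t\mathcal B_t$ is a basis of $S^\lambda$.

Fix a total order refining the Bruhat order. The *leading term* of a function is its restriction to the largest cell meeting its support.

**(B)** Moreover, the elements of $\mathcal B_t$ have linearly independent leading terms, lying in $C_t$.

Form (B) forces $f_t(q)$ to equal $r_t(K)$, the dimension of the space of leading terms in $C_t$ of elements of $S^\lambda$ over the field $K$.

By a *usual order* we mean any of the following, with rows compared lexicographically or colexicographically.

* *Forward orders.* The smaller word has the larger letter at the first differing position. Alternatively, the smaller tableau has the larger row at the highest differing row.
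* *Backward orders.* The smaller word has the smaller letter at the last differing position (James's order on tabloids). Alternatively, the smaller tableau has the smaller row at the lowest differing row.

### Previous results

James [J] proved that $\dim S^\lambda$ is independent of the field. Bases for $(1^n)$ and for hooks come from the homology of buildings (Steinberg, Solomon–Tits, Björner). Following [DJ] and Brandt's thesis, which also treats $(2,2,2)$, Brandt, Dipper, James and Lyle [BDJL] proved (A) and (B) for all two-part partitions. Guo [G] gave a second proof. Andrews [A] gave a tableau construction of the unipotent modules for all $\lambda$.

I know of no solution of either form for general $\lambda$. The literature is cited from memory.

### New results

For $J\subseteq\{1,\dots,n-1\}$ put
$$\pi_J=|U|^{-1}\sum_{u\in U}\theta\Big(\sum_{a\in J}u_{a,a+1}\Big)u .$$

For each nonzero row vector $\xi\in\mathbb F^a$, choose $g_a(\xi)\in GL_a(q)\le GL_n(q)$ whose inverse has $a$-th row $\xi$. Put $g_a(0)=1$. For $\xi=(\xi_1,\dots,\xi_{n-1})\in\prod_a\mathbb F^a$, put
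$$g_\xi=g_{n-1}(\xi_{n-1})\cdots g_1(\xi_1),\qquad J(\xi)=\{a:\xi_a\ne0\}.$$

For a standard tableau $t$, let $V^{(c)}$ be spanned by the $e_a$ with $a$ in the first $c$ columns. This filtration gives each flag $F$ an associated graded flag $\operatorname{gr}F$ in $\bigoplus_c V^{(c)}/V^{(c-1)}=V$. Define $\varepsilon_t(F)=\operatorname{sgn}\sigma$ if $\operatorname{gr}F=\sigma F_t$ with $\sigma$ in the column group of $t$, and $\varepsilon_t(F)=0$ otherwise.

**Theorem A.** *For every $\lambda$ and $R$:*

1. *The elements $m_{w,\xi}=g_\xi\pi_{J(\xi)}[F_w]$ with $J(\xi)\subseteq\operatorname{Des}w$ form a basis of $M^\lambda$.*
2. *The elements $b_{t,\xi}=g_\xi\pi_{J(\xi)}\varepsilon_t$, with $t$ standard and $J(\xi)\subseteq\operatorname{Des}t$, form a basis of $S^\lambda$.*
3. *Each $b_{t,\xi}$ is a power of $q$ times $m_{t,\xi}$, plus a combination of the $m_{w,\xi}$ with $w<t$.*

*Thus (A) holds for all partitions, with $f_t(x)=x^{\operatorname{maj}t}$.*

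**Theorem B.** *Fix $q$, a prime $\ell\nmid q$, and a usual order. There are a partition $\lambda$ and a standard tableau $t$ such that $r_t(K)$ takes different values in characteristics $0$ and $\ell$. Thus (B) is false.*

The partition in Theorem B is very large. I do not determine the smallest counterexample, or whether $r_t$ is polynomial in $q$ in characteristic zero.

**Method.** Mathas [M] studies an exact functor on a Specht module by applying it to the permutation module instead. He recognises the result as another permutation module, $\operatorname{Ind}M(\mu)=M(\mu\cup\omega)$, and reads off a filtration from its tableau basis. Our argument has a similar feature, with the exact functors of twisted invariants under unipotent groups. With blocks of size one, the image of $M^\lambda$ has a tableau basis, and this gives Theorem A. With large equal blocks, the image is a permutation module for a smaller group, carrying a new filtration, and this gives Theorem B.

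## 2. Twisted invariants of permutation modules

Let $T(V)=\bigoplus_\alpha M^\alpha$, with $N$ fixed. Define $(\partial_if)(D)=\sum f(F)$, summed over the flags $F$ obtained from the flag $D$ by enlarging $D^{i+1}$ by one dimension inside $D^i$.

Let $V=W_1\oplus\dots\oplus W_s$, let $\mathcal N$ be the group of block upper unitriangular matrices, and let $\eta_j:W_j\to W_{j+1}$ be linear maps. Put
$$\psi(x)=\theta\Big(\sum_j\operatorname{tr}(\eta_jx_{j,j+1})\Big)\qquad(x\in\mathcal N).$$
Call $f$ *equivariant* if $f(xF)=\psi(x)f(F)$ for all $x\in\mathcal N$. The idempotent $|\mathcal N|^{-1}\sum_x\psi(x)x$ projects onto the equivariant functions. Call a split flag $F_1\oplus\dots\oplus F_s$ *admissible* if $\eta_jF_j^i\subseteq F_{j+1}^{i+1}$ for all $i,j$.

**Lemma 1.** (a) *Equivariant functions vanish at inadmissible split flags. They are determined by their values at admissible ones, and these values are arbitrary.*

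(b) *If $f$ is equivariant and $D=\bigoplus D_j$ is admissible, then*
$$(\partial_if)(D)=\sum_j q^{\sum_{l<j}\dim D_l^i/D_l^{i+1}}\sum_{F_j}f(D_1\oplus\dots\oplus F_j\oplus\dots\oplus D_s),$$
*where $F_j$ is obtained by enlarging $D_j^{i+1}$ by one dimension inside $D_j^i$.*

*Proof.* (a) Each $\mathcal N$-orbit contains exactly one split flag, its associated graded. The stabiliser of a split flag consists of the $x$ whose blocks preserve the filtrations. Under the trace pairing, the annihilator of the filtration-preserving maps consists of the maps raising the filtration degree. So $\psi$ is trivial on the stabiliser exactly when the flag is admissible.

(b) Enlargements of $D^{i+1}$ correspond to points of $\bigoplus_jD_j^i/D_j^{i+1}$. Group these points by the span of their last nonzero component. The sizes of the groups are the stated powers of $q$. Each enlargement is carried to the corresponding split one by an element of the stabiliser of $D$, on which $\psi$ is trivial. ∎

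## 3. Proof of Theorem A

The next lemma is a form of the Gelfand and Bernstein–Zelevinsky analysis of the mirabolic subgroup, which is also used in [J].

**Lemma 2.** *Every $RGL_n(q)$-module $M$ satisfies $M=\bigoplus_\xi g_\xi\pi_{J(\xi)}M$.*

*Proof.* Let $A_a\cong\mathbb F^a$ be the subgroup of $U$ with off-diagonal entries only in column $a+1$. For $J\subseteq\{a+1,\dots,n-1\}$, let $M_{a,J}$ be the eigenspace of $A_{a+1}\cdots A_{n-1}$ for the character $u\mapsto\theta(-\sum_{b\in J}u_{b,b+1})$.

Both $A_a$ and $GL_a(q)$ normalise this group and fix this character. Decomposing $M_{a,J}$ under $A_a$ gives
$$M_{a,J}=M_{a-1,J}\oplus\bigoplus_{0\ne\xi\in\mathbb F^a}g_a(\xi)M_{a-1,J\cup\{a\}}.$$
Iterate from $M_{n-1,\emptyset}=M$ down to $M_{0,J}=\pi_JM$. ∎

**Lemma 3.** *For $t$ standard, $\varepsilon_t\in S^\lambda$. For every $J$, the element $\pi_J\varepsilon_t$ is a power of $q$ times $\pi_J[F_t]$, plus a function supported on cells $w<t$.*

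*Proof.* Consider a sum (1) for $\varepsilon_t$ with a nonzero term. For each column $c\le\lambda_{i+1}$, the space $\operatorname{gr}_cF^i/\operatorname{gr}_cF^{i+2}$ is two-dimensional. There are two choices of $\operatorname{gr}_cX$ allowed by $\varepsilon_t$, and they give opposite signs.

Since $\dim D/F^{i+2}<\lambda_{i+1}$, some such column has $\operatorname{gr}_cD=\operatorname{gr}_cF^{i+2}$. The number of $X$ between $D$ and $F^i$ with prescribed graded pieces, lying between those of $D$ and $F^i$, depends only on the dimensions of the pieces. Exchanging the two choices in this column therefore cancels the sum. So $\varepsilon_t\in S^\lambda$.

Now let $\operatorname{gr}F=\sigma F_t$, and let $\mu$ be the shape formed by the entries $\le a$ of $t$. Primes denote conjugate partitions. For $j\le\lambda_i$, the space $F^i\cap V^{(j)}$ has dimension $\sum_{c\le j}(\lambda'_c-i+1)$, and $V_a\cap V^{(j)}$ has codimension $\sum_{c\le j}(\lambda'_c-\mu'_c)$ in $V^{(j)}$. Hence
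$$\dim (F^i\cap V_a)\ge\sum_{c\le j}(\mu'_c-i+1), \tag{2}$$
and equality forces these two subspaces to span $V^{(j)}$. For $j=\mu_i$ the right side is $d_t(i,a)$. So $F$ lies in a cell $\le t$.

Suppose $F\in C_t$. For a node $(i,j)$ take $a=t(i,j)-1$. Then $\mu_i=j-1$ and $\mu'_j=i-1$, so (2) is an equality for this $j$. The coordinate subspace $\operatorname{gr}_jF^i$ is therefore complementary to the span of the top $i-1$ entries of column $j$. This holds for all nodes, so $\sigma=1$.

The flags with $\operatorname{gr}F=F_t$ are uniquely of the form $uF_t$, where $u-1$ is supported on the pairs $(a,b)$ with $a$ strictly above and strictly left of $b$ in $t$. Such pairs satisfy $b\ge a+2$. Hence $u\in U$ and $\pi_Ju=\pi_J$, which proves the last assertion. ∎

**Lemma 4.** *If $f\in S^\lambda$ and $w$ is Bruhat-maximal among the cells meeting its support, then $w$ is standard.*

*Proof.* We use a $q$-version of Garnir's argument. Translating by $U$, assume $f(F_w)\ne0$. If $w$ is not standard, some prefix $w_1\dots w_a$ has content $\mu$ with $\mu_{i+1}>\mu_i$ for some $i$.

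Work in $F_w^i/F_w^{i+2}$, and regard $f$ as a function of the subspace $X$ of dimension $d=\lambda_{i+1}$. Let $A$ be spanned by the $e_b$ with $b>a$ and $w_b=i+1$. Let $C$ be spanned by all the basis vectors except those with $b\le a$ and $w_b=i$. Then $\dim A+\operatorname{codim}C<d$.

For a hyperplane $H$ we have
$$1_{X\subseteq H}=1-q^{1-d}\sum_{\text{points }p\not\subseteq H}1_{p\subseteq X}.$$
Multiplying such identities shows that $1_{A\subseteq X\subseteq C}$ is a combination of functions $1_{D\subseteq X}$ with $\dim D<d$. So (1) gives $\sum_{A\subseteq X\subseteq C}f(X)=0$.

For the term $F_w$, the space $X/A$ is spanned by an initial segment of the ordered basis of $C/A$. All other terms therefore lie in cells $>w$. This gives $f(F_w)=0$, a contradiction. ∎

*Proof of Theorem A.* By Lemma 1(a) with blocks of size one, $\pi_JM^\lambda$ has basis $\{\pi_J[F_w]:J\subseteq\operatorname{Des}w\}$, with at most one element in each cell.

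By Lemma 3, the $\pi_J\varepsilon_t$ with $t$ standard and $J\subseteq\operatorname{Des}t$ lie in $\pi_JS^\lambda$. They are triangular with respect to this basis, with invertible leading coefficients. By Lemma 4, the leading term of any nonzero element of $\pi_JS^\lambda$ can be removed by subtracting a multiple of one of them. So they form a basis of $\pi_JS^\lambda$.

Now apply Lemma 2 to $M^\lambda$ and $S^\lambda$. The number of $\xi$ with $J(\xi)\subseteq\operatorname{Des}t$ is $\prod_{a\in\operatorname{Des}t}q^a=q^{\operatorname{maj}t}$. ∎

## 4. A reduction for Theorem B

From now on, functions take values in a finite extension $K$ of $\mathbb Q_\ell$ containing $R_0$ and $v=\sqrt q$. Let $\mathcal O$ be its valuation ring and $\overline{\mathcal O}$ its residue field. *Integral* means $\mathcal O$-valued.

Consider a finite set partitioned into totally ordered cells. Call a space $Y$ of functions on it *pure* if, whenever $y\in Y$ is integral on an upper set of cells, some integral element of $Y$ agrees with $y$ on that upper set.

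**Lemma 5.** *If $r_t(K)=r_t(\overline{\mathcal O})$ for all standard $t$, then $S^\lambda_K$ is pure.*

*Proof.* By Theorem A, $S^\lambda$ commutes with base change from $\mathcal O$. By Lemma 4 and the hypothesis, restriction from $S^\lambda_{\mathcal O}$ to an upper set has the same rank over $K$ and over $\overline{\mathcal O}$. Its cokernel is therefore torsion-free. ∎

We use two standard facts about quantum groups.

**(Q1)** [BLM] The algebra $U_v(\mathfrak{gl}_N)$ acts on $T(V)$, commuting with $GL(V)$. On $M^\alpha$ we have $\mathsf E_i=v^{-\alpha_i}\partial_i$ and $\mathsf K_i=v^{\alpha_i-\alpha_{i+1}}$, and $\mathsf F_i$ is a nonzero multiple of the transpose of $\partial_i$.

**(Q2)** [APW, Ja] As $v$ is not a root of unity, finite-dimensional modules are semisimple. The dual of the simple module $L(\nu)$ is generated over $U_v^+$ by a lowest weight vector, subject only to being killed by the $\mathsf E_i^{\nu_i-\nu_{i+1}+1}$.

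By adjunction, (Q2) has the following consequence. Let $f_\nu$ be a highest weight vector of $L(\nu)$, and let $y$ be a weight vector of another module, killed by these same powers. Then some weight vector in $L(\nu)\otimes U_v^+y$ is killed by all $\mathsf E_i$ and has component $f_\nu\otimes y$ along $f_\nu$.

On functions on subspaces, let ${\downarrow}[X]$ be the sum of the hyperplanes of $X$, and let ${\uparrow}[X]$ be the sum of the subspaces containing $X$ as a hyperplane. Decomposing into $\mathfrak{sl}_2$-strings gives the following.

**(Q3)** On functions on subspaces of dimension $b$ and codimension $a$, we have $\ker{\downarrow}^{b-c}=\ker{\uparrow}^{a-c}$ for $0\le c<\min(a,b)$. Also, $\uparrow$ is surjective if $b\ge a-1$.

### One reference basis for each subspace

The Schubert cell of a subspace, relative to an ordered basis, is recorded by the set of positions at which its intersections with the initial spans jump. The Bruhat order compares these sets componentwise.

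Consider chains $0=X_0\subset X_1\subset\dots\subset X_s\subset X_{s+1}=W$ with $\dim X_j/X_{j-1}=a_j$. Fix integers $0\le c_j<\min(a_j,a_{j+1})$, and put
$$Y=\bigcap_j\ker{\uparrow}_j^{\,a_{j+1}-c_j}=\bigcap_j\ker{\downarrow}_j^{\,a_j-c_j}. \tag{3}$$
Here ${\uparrow}_j$ and ${\downarrow}_j$ move $X_j$ between its fixed neighbours. When $c_j=0$, the $j$-th condition says that the sum over $X_j$ vanishes.

Choose $s$ *unrelated* ordered bases of $W$. The *cell* of a chain is the tuple whose $j$-th entry is the Schubert cell of $X_j$ for the $j$-th basis. Write $\sigma\prec\tau$ if $\sigma_j<\tau_j$ in the Bruhat order at the first $j$ where the tuples differ. We use the same notation for chains in these cells.

**Proposition 6.** *Given these data and a usual order, there are a partition $\lambda$ and a total order refining $\prec$ such that purity of $S_K^\lambda$ implies purity of $Y$.*

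*Proof.* For a backward order, first replace chains by their annihilators and bases by their reversed duals. By (3), this gives a space of the same kind, with $\prec$ now decided at the last differing index.

*The module.* Put $N=s+1$ and $\delta_i=a_i-c_i-1$. Let $\nu$ be the partition with $\delta_i$ columns of height $i$, for $1\le i\le s$. Apply Lemma 1 to $V=V'\oplus V''$, defined as follows.

* $V'$ has one block of size one for each node of $\nu$, read down successive columns. Take $\eta=1$ within a column and $\eta=0$ between columns.
* $V''$ consists of $s$ copies of $W$, with $\eta=\mathrm{id}$ between consecutive copies. The $j$-th copy carries the $j$-th ordered basis.
* Between $V'$ and $V''$ take $\eta=0$.

Let $T'$ and $T''$ be the spaces of equivariant functions for $V'$ and $V''$. They are $U_v(\mathfrak{gl}_N)$-modules by (Q1).

Admissible flags in $V'$ correspond to words that increase strictly down each column. The word $w_\nu$ filling each column with $1,2,\dots$ is letterwise smallest. It gives a basis vector $f_\nu\in T'$ of weight $\nu$, and all other basis vectors have lower weight. So $f_\nu$ generates a copy of $L(\nu)$.

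In $V''$, admissibility forces $F_j^j=W$ and $F_j^{j+2}=0$. It then says exactly that the spaces $X_j=F_j^{j+1}$ form a chain. So $T''$ is the permutation module on chains in $W$. By Lemma 1(b), $\mathsf E_i$ acts on each weight space as a nonzero multiple of ${\downarrow}_i$.

Our chains have weight $\alpha$ with $\alpha_i=\dim W-a_i$. Put $\lambda=\nu+\alpha$. This is a partition, since $\lambda_i-\lambda_{i+1}=a_{i+1}-c_i-1\ge0$.

For $f'\in T'$ and $f''\in T''$ of weights $\alpha'$ and $\alpha''$, identify $f'\otimes f''$ with the equivariant function
$$F'\oplus F''\longmapsto v^{-\sum_{j<l}\alpha'_j\alpha''_l}f'(F')f''(F'').$$
By Lemma 1(b), $\mathsf E_i$ then acts as $\mathsf E_i\otimes\mathsf K_i^{-1}+1\otimes\mathsf E_i$. In characteristic zero, (1) says exactly that all $\mathsf E_i$ kill $f$.

*The order.* A cell $\sigma$ of chains gives a word $w(\sigma)$. It begins with $w_\nu$, and its $j$-th subsequent block has the letter $j+1$ at the positions $\sigma_j$ and the letter $j$ elsewhere. Order the cells by applying the usual order to these words. Forward orders are decided by the first differing $\sigma_j$, and backward orders by the last, so this order refines $\prec$.

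*Restriction.* Let $f\in S_K^\lambda$ be equivariant, with component $f_\nu\otimes y$ along $f_\nu$. We claim that $y\in Y$.

Let $\rho_i$ be the $i$-th simple root, and let $f_j$ be the component of $f$ with $T'$-weight $\nu-j\rho_i$. Then
$$(1\otimes\mathsf E_i)f_j=-(\mathsf E_i\otimes\mathsf K_i^{-1})f_{j+1}.$$
Also $f_{\delta_i+1}=0$, because $\nu-(\delta_i+1)\rho_i$ is the reflection of $\nu+\rho_i$, which is not a weight of $T'$. The two displayed operators commute up to a scalar, so $\mathsf E_i^{\delta_i+1}y=0$. This proves the claim.

*Extension.* Conversely, let $y\in Y$. By (Q2), there is an equivariant $f\in S^\lambda_K$ in $T'\otimes U_v^+y$ with component $f_\nu\otimes y$.

Let $w$ be a word occurring in any other component. Its $V'$-part is letterwise at least $w_\nu$ and differs from it. Its $V''$-part comes from shrinking a chain in the support of $y$, say one in the cell $\sigma$. Then $d_w(i,a)\ge d_{w(\sigma)}(i,a)$ for all $i,a$. For $a\le\dim V'$ this is immediate. For larger $a$ it holds because shrinking cannot increase the dimension of the image of $F^i$ in $V/V_a$. Hence $w<w(\sigma)$.

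*Purity.* Let $y\in Y$ be integral and nonzero on an upper set, and let $\sigma$ be its leading cell. Its extension $f$ has leading cell $w(\sigma)$ and is integral there. By purity, some integral element of $S_K^\lambda$ agrees with $f$ on $w(\sigma)$ and on all higher cells.

Project this element onto the equivariant functions. The projection preserves integrality and, since $\mathcal N\le U$, it preserves the agreement with $f$. Restriction now gives an integral $y'\in Y$ such that $y-y'$ is supported below $\sigma$. Repeat until the remainder vanishes on the upper set. ∎

It remains to construct a space $Y$ that is not pure for any total order refining $\prec$.

## 5. Three constructions

### 5.1 Imposing an arbitrary set of points

Let $p_1,\dots,p_r$ be nonzero vectors of a space $\overline W$. Put
$$W=\overline W\oplus\langle u_1,\dots,u_r,b_2,\dots,b_r\rangle,$$
with the new vectors independent, and put $b_1=b_{r+1}=0$. Define
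$$Z_0=0,\qquad Z_j=Z_{j-1}+\langle b_j,u_j\rangle,\qquad B_j=\langle p_j,b_{j+1}\rangle .$$

The $j$-th reference basis begins with a basis of $Z_{j-1}$, then a basis of $B_j$, then $u_j$. For $j\ge2$ it ends with $b_j$, and its other vectors span the hyperplane $H_j$ spanned by $\overline W$ and the new vectors other than $b_j$.

A *$j$-cycle in $X$* is a function on chains $X_1\subset\dots\subset X_j\subseteq X$, with $\dim X_i=2i-1$, whose sum over any one $X_i$ vanishes. Write $Z$ for the chain $(Z_1,\dots,Z_j)$.

**Lemma 7.** (a) *For each nonzero $p\in\{p_1,\dots,p_j,b_{j+1}\}$, there is a $j$-cycle $\omega_j^p$ in $Z_j+\langle p\rangle$ equal to $[Z]$ plus terms $\prec Z$.*

(b) *Let $\omega$ be a $j$-cycle in $X\supseteq Z_j$ that vanishes on all chains $\succ Z$, with $\omega(Z)\ne0$. Then $X$ contains one of $p_1,\dots,p_{j-1}$ or a nonzero vector of $B_j$.*

*Proof.* (a) Take $\omega_1^p=[\langle u_1\rangle]-[\langle p\rangle]$. For $j\ge2$, write $[x,y]=[Z_{j-1}+\langle x,y\rangle]$, and let products denote concatenation of chains. If $p\in B_j$, take
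$$\omega_j^p=\omega_{j-1}^{b_j}\big([b_j,u_j]-[b_j,p]\big).$$
Otherwise take
$$\omega_j^p=\omega_{j-1}^{b_j}\big([b_j,u_j]-[b_j,p]\big)+\omega_{j-1}^{p}\big([b_j,p]-[u_j,p]\big).$$
These are cycles. Apart from $Z$, the only surviving term beginning with $(Z_1,\dots,Z_{j-1})$ ends in $[b_j,p]$ in the first case, and in $[u_j,p]$ in the second. This last subspace is Bruhat-below $Z_j$, because $p\in B_j$ and $p\in H_j$ respectively.

(b) Suppose $X$ contains no such vector. If $j=1$, every point of $X$ other than $Z_1$ lies in a higher cell, so $\omega(Z)=0$.

Let $j\ge2$, and suppose $\omega(Z_1,\dots,Z_{j-1},X_j)\neq0$. Apply induction to the $(j-1)$-cycle $\omega(\,\cdot\,,X_j)$. It shows that $X_j$ contains a nonzero vector of $\langle p_{j-1},b_j\rangle$. Since $b_j\in X$ and $p_{j-1}\notin X$, we get $b_j\in X_j$.

Thus $X_j=Z_{j-1}+\langle b_j,x\rangle$ for some $x\in H_j$. As $X_j$ is not Bruhat-above $Z_j$, we have $x\in Z_{j-1}+B_j+\langle u_j\rangle$. Since $X\cap B_j=0$, this forces $X_j=Z_j$. The vanishing of the sum over $X_j$ now gives $\omega(Z)=0$, a contradiction. ∎

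### 5.2 Harmonic functions

Let $\mathcal H_k(E)$ be the kernel of $\uparrow$ on functions on subspaces of codimension $k$ in a space $E$. For $B'\subseteq E$, extension by zero embeds $\mathcal H_k(E/B')$ in $\mathcal H_k(E)$.

**Lemma 8.** *Let $B\subseteq E$ have dimension $k$.*

(a) *If $\dim E\ge3k$, every integral function on the complements of $B$ extends to an integral element of $\mathcal H_k(E)$.*

(b) *Let $\dim E\ge3k+1$, and let $P$ be a set of points containing all points of $B$. If $x\in\mathcal H_k(E)$ is supported on subspaces containing a point of $P$, then $x\in\sum_{p\in P}\mathcal H_k(E/p)$.*

*Proof.* (a) Dually, we must extend functions on the complements of a subspace $A$ of codimension $k$ to elements of $\ker{\downarrow}$. Fix a complement $\Pi=\langle y_1,\dots,y_k\rangle$. The complements are the graphs of the maps $\mu\in\operatorname{Hom}(\Pi,A)$. It suffices to extend each character $\mu\mapsto\theta(\operatorname{tr}\eta\mu)$, where $\eta:A\to\Pi$.

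Since $\dim A\ge 2k$, we can choose independent $x_1,\dots,x_k\in\ker\eta$. Take the function $\varepsilon_t$ of shape $(k,k)$ whose $c$-th column has the basis vector $x_c$ above $y_c$, and extend it by zero. It lies in $\ker\downarrow$ by Lemma 3.

A subspace having some graded piece $\langle x_c\rangle$ meets $A$. So on complements, $\varepsilon_t$ is the indicator function of the subgroup
$$\{\mu:\mu(y_c)\in\langle x_1,\dots,x_{c-1}\rangle\text{ for all }c\}.$$
The character is trivial on this subgroup. Averaging the translates of $\varepsilon_t$ under $\operatorname{Hom}(\Pi,A)$ against the character gives the required extension, up to a power of $q$.

(b) Each complement $\Lambda$ of $B$ in the support of $x$ contains some $p\in P$. By (a) for $E/p$, some element of $\mathcal H_k(E/p)$ restricts to $[\Lambda]$ on the complements of $B$. So we may assume that $x$ vanishes on these complements.

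Choose $B'\neq0$ of minimal dimension among the spaces $\Lambda\cap B$ with $x(\Lambda)\ne0$. Let $x'$ be the part of $x$ supported on $\Lambda\cap B=B'$. If $\Gamma\cap B=B'$, then minimality gives $({\uparrow}x')(\Gamma)=({\uparrow}x)(\Gamma)=0$. So ${\uparrow}x'$ is supported on subspaces $\Gamma$ with $\Gamma\cap B\supsetneq B'$.

Apply the surjectivity in (Q3) to each $E/(\Gamma\cap B)$. It gives ${\uparrow}x'={\uparrow}x''$ with $x''$ supported on $\Lambda\cap B\supsetneq B'$. Subtract $x'-x''\in\mathcal H_k(E/B')$ from $x$ and repeat. The process terminates, because each step removes $B'$ and introduces only larger intersections. ∎

### 5.3 A configuration with torsion

For a set $Q$ of points, a *$Q$-line* is a line all of whose points lie in $Q$. For a function $h$ on $Q$ and a $Q$-line $L$, put $h(L)=\sum_{z\subset L}h(z)$.

**Lemma 9.** *There are spaces $A$ and $G$ with $\dim G=2$, a set $Q$ of points of $A\oplus G$ outside $A$, and a function $h_0:Q\to K$ such that:*

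* *$h_0(L)\in\mathcal O$ for every $Q$-line $L$;*
* *no integral $h$ satisfies $h(L)=h_0(L)$ for every $Q$-line $L$.*

*Proof.* Let $I=\{0,\dots,\ell-1\}^2$. Choose three points $\gamma_1,\gamma_2,\gamma_3$ of $G$. Define $\tau_\gamma(i,j)$ to be $i$, $j$ and $-((i+j)\bmod\ell)$ for these three points respectively, and $0$ for every other point $\gamma$. Then $\sum_\gamma\tau_\gamma(i,j)/\ell$ is the carry $\lfloor(i+j)/\ell\rfloor$.

Let $\mathcal E$ be the set of pairs $\epsilon=(\gamma,\{a,a'\})$ with $a\ne a'$ in $I$ and $\tau_\gamma(a)=\tau_\gamma(a')$. For each such pair choose $g_\epsilon\in G\setminus\gamma$. Define a surjection
$$(G\otimes\mathbb F^I)\oplus\mathbb F^{\mathcal E}\to G,\qquad g\otimes e_a\mapsto g,\quad e_\epsilon\mapsto g_\epsilon.$$
Let $A$ be its kernel, and identify the source with $A\oplus G$. Let $Q$ consist of the points outside $A$ that lie in one of the spaces
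$$L_a=G\otimes e_a,\qquad \Pi_\epsilon=\gamma\otimes\langle e_a,e_{a'}\rangle+\langle e_\epsilon\rangle.$$

*Every $Q$-line is some $L_a$ or lies in some $\Pi_\epsilon$.* If the $e_\epsilon$-coordinate is not identically zero on a $Q$-line, it is nonzero at $q\ge2$ of its points. These points lie in $\Pi_\epsilon$, so the line does too.

Otherwise all its points are pure tensors, and the line maps isomorphically to $G$. It is then $G\otimes y$, where $y$ has coordinate sum 1. If $y$ is not a basis vector, its support is a pair $\{a,a'\}$ with $\tau_\gamma(a)=\tau_\gamma(a')$ for every $\gamma$. This is impossible.

*The function.* Put $h_0(\gamma\otimes e_a)=\tau_\gamma(a)/\ell$. On $\Pi_\epsilon$, let $h_0$ be $\tau_\gamma(a)/\ell$ at the points over $\gamma$, the negative of this at the points over $\langle g_\epsilon\rangle$, and zero elsewhere. Then $Q$-lines in $\Pi_\epsilon$ have sum zero, and $h_0(L_{(i,j)})=\lfloor(i+j)/\ell\rfloor$.

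Suppose an integral $h$ has the same line sums. The $q$ $Q$-lines of $\Pi_\epsilon$ through a given point over $\gamma$ cover each point over the other points of $G$ exactly once. Comparing two such families gives $h(\gamma\otimes e_a)=h(\gamma\otimes e_{a'})$. Hence
$$\lfloor(i+j)/\ell\rfloor=h_1(i)+h_2(j)+h_3((i+j)\bmod\ell)+\text{constant},$$
with $h_1,h_2,h_3$ integral. Sum over $i$, and subtract the result for $j=0$ from that for $j=1$. This gives $1=\ell\,(h_2(1)-h_2(0))$, which is impossible in $\mathcal O$. ∎

## 6. Proof of Theorem B

Take $A,G,Q,h_0$ from Lemma 9. Put $m=\dim A$ and $k=m+1$, and let
$$\overline W=A\oplus D\oplus\langle o\rangle\oplus G,\qquad\dim D=2m+1.$$
Thus $\dim\overline W=3k+1$. Order a basis by listing the summands in the order shown.

For $\mu:G\to A$, let $L_\mu$ be its graph and put $\Lambda_\mu=D\oplus L_\mu$. Every $Q$-line is some $L_\mu$. The $\Lambda_\mu$ are complements of $B=A+\langle o\rangle$. They all lie in the Schubert cell $\kappa$ whose positions are those of $D$ and $G$. A subspace $\Lambda$ of codimension $k$ lies in a cell $\le\kappa$ exactly when $\Lambda+A+D\ne\overline W$.

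**Lemma 10.** (a) *For each point $z$ of $A\oplus G$ outside $A$, there is $x_z\in\mathcal H_k(\overline W)$, supported on cells $\le\kappa$, with $x_z(\Lambda_\mu)=1_{z\subset L_\mu}$.*

(b) *Let $x\in\mathcal H_k(\overline W)$ be integral and vanish on all cells Bruhat-above $\kappa$. Then there is an integral function $h$ on points with $x(\Lambda_\mu)=\sum_{z\subset L_\mu}h(z)$ for all $\mu$.*

*Proof.* (a) Put $C=A+D+z$, which has codimension 2. By Lemma 8(a), choose $\varphi\in\mathcal H_{m}(C)$ restricting to $[D+z]$ on the complements of $A$. Put
$$x_z(\Lambda)=\varphi(\Lambda\cap C)\big(1_{\Lambda+C=G+C}-1_{\Lambda+C=\langle o\rangle+C}\big).$$
The two factors are killed by $\uparrow$, on $C$ and on $\overline W/C$ respectively. Lemma 1(b), applied in the dual space with two blocks and $\eta=0$, gives ${\uparrow}x_z=0$. The support and the values are as stated.

(b) Put $A'=D\oplus\langle o\rangle\oplus G$ and $H_0=D\oplus G$. Let $\eta:A\to G$ be surjective, and let $\eta':A\to H_0$ be any lift of it. For a hyperplane $H$ of $A'$ containing $\operatorname{im}\eta'$, put
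$$\widehat x(H)=\sum_{\mu:H\to A}\theta(\operatorname{tr}\mu\eta')\,x(\operatorname{graph}\mu).$$
Evaluate ${\uparrow}x=0$ at the graph of $\tilde\mu:A'\to A$, multiply by $\theta(\operatorname{tr}\tilde\mu\eta')$, and sum over $\tilde\mu$. Orthogonality of characters gives
$$\sum_{H\supseteq\operatorname{im}\eta'}\widehat x(H)=0.$$

If $H\ne H_0$ in this sum, then $H\not\supseteq D$, since $D+\operatorname{im}\eta'=H_0$. Graphs over such an $H$ lie in cells above $\kappa$. Hence $\widehat x(H_0)=0$. Summing over all lifts $\eta'$ gives
$$\sum_{\mu:G\to A}\theta(\operatorname{tr}\mu\eta)\,x(\Lambda_\mu)=0.$$

So the Fourier expansion of $\mu\mapsto x(\Lambda_\mu)$ involves only maps $\eta$ of rank at most one. Its coefficients are integral, because $q$ is a unit. If $\operatorname{im}\eta$ lies in a point $\gamma$ of $G$, the corresponding character depends only on the point of $L_\mu$ over $\gamma$. Collecting terms gives $h$. ∎

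**The space $Y$.** Let $\widetilde Q$ be the set of points of $D\oplus A\oplus G$ whose projection to $A\oplus G$ is zero or belongs to $Q$. Let $P$ be the set of all other points of $\overline W$. Then $P$ contains every point of $B$.

A subspace containing no point of $P$ lies in $D\oplus A\oplus G$, and its projection to $A\oplus G$ meets $A$ trivially. That projection therefore has dimension at most 2. Counting dimensions gives:

$(*)$ A subspace of codimension $k$ in $\overline W$ contains no point of $P$ if and only if it equals $D\oplus L$ for a $Q$-line $L$.

Apply §5.1 to vectors $p_1,\dots,p_r$ representing $P$. Let $Y$ be the space (3) on chains $X_1\subset\dots\subset X_{r+1}$ in $W$, where

* $\dim X_j=2j-1$ and $c_j=0$ for $j\le r$;
* $\operatorname{codim}X_{r+1}=k$ and $c_{r+1}=k-1$, so that the last condition is ${\uparrow}_{r+1}y=0$.

The last reference basis lists a basis of $Z_r$, followed by the basis of $\overline W$. Identify $W/Z_r$ with $\overline W$.

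Suppose, for a contradiction, that $Y$ is pure for some total order refining $\prec$. Let $\Omega$ be the union of the cells strictly above the cell of $(Z,\Lambda_\mu)$ in this order.

**An element integral on $\Omega$.** Put $x_1=\sum_{z\in Q}h_0(z)x_z$. By Lemma 8(a), there is an integral $x_2\in\mathcal H_k(\overline W)$ with $x_2(D\oplus L)=h_0(L)$ for every $Q$-line $L$. Then $x_1-x_2$ vanishes on all these $D\oplus L$. By $(*)$ and Lemma 8(b),
$$x_1-x_2=\sum_{j=1}^r\varphi_j,\qquad\varphi_j\in\mathcal H_k(\overline W/\langle p_j\rangle).$$
Regard $\varphi_j$ as a function supported on subspaces containing $Z_r+\langle p_j\rangle$, and define
$$y(X_1,\dots,X_{r+1})=\sum_j\omega_r^{p_j}(X_1,\dots,X_r)\,\varphi_j(X_{r+1}).$$
Each summand lies in $Y$, because $\omega_r^{p_j}$ is a cycle in $Z_r+\langle p_j\rangle$ and $\varphi_j$ is harmonic on the quotient by that space.

By Lemma 7(a), $y(Z,\cdot)=x_1-x_2$, and every other chain in the support of $y$ has $(X_1,\dots,X_r)\prec Z$. Since $x_1$ is supported on cells $\le\kappa$ and $x_2$ is integral, $y$ is integral on $\Omega$.

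**The contradiction.** By purity, some integral $y'\in Y$ agrees with $y$ on $\Omega$. In particular, $y'$ vanishes whenever $(X_1,\dots,X_r)\succ Z$.

Put $x'=y'(Z,\cdot)\in\mathcal H_k(\overline W)$. By Lemma 7(b) and $(*)$, we have $x'(D\oplus L)=0$ for every $Q$-line $L$. On cells Bruhat-above $\kappa$ we have $x'=x_1-x_2=-x_2$.

Thus $x'+x_2$ is an integral element of $\mathcal H_k(\overline W)$ that vanishes on the cells Bruhat-above $\kappa$. It takes the value $h_0(L)$ at $D\oplus L$ for every $Q$-line $L$. Lemma 10(b) gives an integral $h$ with $h(L)=h_0(L)$ for all $Q$-lines, contradicting Lemma 9.

So $Y$ is not pure for any total order refining $\prec$. By Proposition 6, some $S_K^\lambda$ is not pure. By Lemma 5, $r_t(K)\ne r_t(\overline{\mathcal O})$ for some standard $\lambda$-tableau $t$. The equations (1) have integer coefficients, so these dimensions depend only on the characteristic. This proves Theorem B. ∎
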